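\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\begin{center}
{\Large Relaxation of the open KPZ equation:\\[4pt]
Baxter equation and dynamical exponent from SOV}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the rate at which the KPZ equation on a long interval relaxes to its stationary state, for all boundary parameters $u,v\geq0$. This covers the maximal current phase, its two edges and the triple point. On an interval of length $\ell$ the spectral gap is asymptotic to $\gamma\,\ell^{-3/2}$, with an explicit constant $\gamma>0$ that depends only on how many of $u,v$ vanish. The proof passes through exact equations satisfied by the gap at every finite $\ell$. To obtain them we turn the discrete separation of variables (SOV) relations of the open XXZ chain into a functional equation of Baxter type. We then locate the zeros of the $Q$-function of the first excited state and prove that the lattice semigroups converge in norm. No assumption on Bethe roots is made.
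\end{abstract}

\tableofcontents

\section{Introduction}

Kardar, Parisi and Zhang \cite{KPZ} predicted that a one-dimensional interface of length $\ell$ governed by their equation relaxes in a time of order $\ell^{3/2}$. In spectral terms, the gap of the Markov semigroup of the height profile should close like $\ell^{-3/2}$. To our knowledge this statement has not been proved for the KPZ equation itself. The main obstacle is the lack of reversibility. Energy estimates see only the symmetric part of the generator, and they give the diffusive rate $\ell^{-2}$; see \cite{GuP} for the periodic case.

The equation on an interval was obtained from the open asymmetric exclusion process (ASEP) by Corwin and Shen \cite{CS} and Parekh \cite{Par1}. Its stationary measure was constructed by Corwin and Knizel \cite{CK}. Ergodicity was proved in \cite{KM,Par2}, without information on how the rate depends on the length. The variance estimates of \cite{DGK,CDZ} exhibit the scale $\ell^{3/2}$ but do not bound the gap. On the lattice, the mixing time of the totally asymmetric process (TASEP) on $N$ sites has order $N^{3/2}$ in the maximal current phase \cite{Sch,SS}. Ferrari and Schmid \cite{FS} treat weak asymmetry at the triple point. In the scaling that leads to the KPZ equation their bounds carry powers of $\log N$, so they do not pass to the continuum.

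The Bethe ansatz gives sharper predictions. De Gier and Essler \cite{dGE1,dGE2} computed gaps of the open ASEP at fixed asymmetry, selecting the relevant Bethe roots on numerical evidence. Godreau and Prolhac \cite{GP1,GP2} found closed formulas for the TASEP in and near the maximal current phase. For weak asymmetry on a ring, a perturbative expansion of the gap is given in \cite{Pro}. Lazarescu and Pasquier \cite{LP} derived a quantum Wronskian relation for the open ASEP from a $Q$-operator. A scaling limit of their equations is used in \cite{BLD2} to compute cumulants of the KPZ height.

We start from the idea of Kitanine, Maillet and Niccoli \cite{KMN}. An eigenvalue of the open XXZ transfer matrix satisfies finitely many quadratic SOV relations, and a count of zeros turns these into a functional equation with an explicit inhomogeneous term. Their $Q$-function is a polynomial whose degree grows with the chain. We apply the same reasoning to a $Q$-function normalized at the origin, which has a continuum limit. The limiting equation is
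\begin{equation}\label{intro}
Q(\la)Q(-\la)=Q(1+\la)Q(1-\la)+C\,e^{\ell\la^2}\,
\frac{\Gamma(u\pm\la)\Gamma(v\pm\la)}{\Gamma(\pm2\la)},
\end{equation}
where $\Gamma(u\pm\la)=\Gamma(u+\la)\Gamma(u-\la)$. The gap $g$ appears in the expansion $Q(\la)=1+2g\la^{-2}+\dots$ at $+\infty$. We prove that it comes from a solution with $C>0$ and exactly two zeros in the right half-plane, and we find their quantization condition. From this we deduce that $g\sim\gamma\,\ell^{-3/2}$.

Section 2 introduces the models and recalls the properties of the transfer matrix. Section 3 derives the functional equation on the lattice and locates the zeros of $Q$. Section 4 shows that the lattice gap converges to that of the KPZ equation. The two main results are Theorem \ref{exact}, which gives the equations at finite length, and Theorem \ref{main}, which gives the asymptotics.

\section{The open KPZ equation and its integrable discretization}

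\subsection{The two models}

Fix $\ell>0$ and $u,v\geq0$. The open KPZ equation is solved by $h=\log Z$, where
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_y^2Z+Z\dot W,\qquad
\partial_yZ|_{y=0}=(u-\tfrac12)Z,\qquad
\partial_yZ|_{y=\ell}=-(v-\tfrac12)Z .
\end{equation}
Here $y\in[0,\ell]$ and $\dot W$ is space-time white noise. The profile $X_t=h(t,\cdot)-h(t,0)$ is a Markov process on $C[0,\ell]$ with a unique stationary law $\mu$ \cite{CK,KM,Par2}.\footnote{These papers take $\ell=1$. We use uniqueness only to name the measure. For every $\ell$, our statements are proved for each limit point of the lattice stationary measures, and Lemma \ref{process} shows that such a limit point is stationary.} Let $P_t$ be its semigroup on $L^2(\mu)$ and $\Pi$ the projection onto constants. The relaxation rate is
\begin{equation}\label{gap}
g=g(\ell,u,v)=-\lim_{t\to\infty}t^{-1}\log\|P_t-\Pi\| .
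\end{equation}

The open ASEP has configurations $\eta\in\{0,1\}^N$, $N\geq2$, and parameters $0\leq q<1$ and $a,b>0$. Particles jump to empty neighbouring sites, at rate $1$ to the right and $q$ to the left. Site $1$ is filled at rate $1/(1+a)$ and emptied at rate $qa/(1+a)$. Site $N$ is emptied at rate $1/(1+b)$ and filled at rate $qb/(1+b)$. We write $M$ for the Markov matrix acting on probability vectors. Its bulk term $w$ vanishes on $00$ and $11$, and equals $\left(\begin{smallmatrix}-q&1\\ q&-1\end{smallmatrix}\right)$ in the basis $01,10$.

The KPZ scaling is $N\to\infty$ with
\begin{equation}\label{scaling}
\ep=2\sqrt{\ell/N},\qquad q=e^{-\ep},\qquad a=q^{u+1/N},\qquad b=q^{v+1/N},
\end{equation}
and with time accelerated by $8\ep^{-4}$. The terms $1/N$ ensure that $a,b<1$.

\subsection{Transfer matrix and SOV relations}

Set $\check R_j=1+\frac{1+x}{1+qx}w_{j,j+1}$ and $\vartheta=\frac{(1+x)(b-qx)}{1-q^2x^2}$. The boundary matrices are
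\[
\mathsf K^-=1+\frac{1-x^2}{(1-ax)(1+qx)}\begin{pmatrix}-1&qa\\1&-qa\end{pmatrix},\qquad
\mathsf K^+=\frac{1-qx^2}{(1-bx)(1+qx)}\begin{pmatrix}1-q\vartheta&1\\ b&b-\vartheta\end{pmatrix}.
\]
With an auxiliary site $N+1$, Sklyanin's transfer matrix is
\[
T(x)=\operatorname{tr}_{N+1}\bigl[\mathsf K^+_{N+1}\,\check R_N\cdots\check R_1\,\mathsf K^-_1\,\check R_1\cdots\check R_N\bigr].
\]
Our spectral parameter is the opposite of that in \cite{CRV,CN}. We also put
\[
p(x)=(1-ax)(1-bx)(1+qx)^2,\qquad
\Delta(x)=q^{N+1}\frac{(1+x)^{2N+2}(1-x^2)(qx-a)(qx-b)}{(1+qx)^{2N}(1-q^2x^2)\,p(x)} .
\]
By inspection, $pT$ and $p\Delta$ are holomorphic for $|x|<1/q$. At $x^2=1/q$ they satisfy $pT=0$ and $p\Delta=-p$. Moreover $\Delta(x)\Delta(1/(qx))=1$ for $q>0$.

\begin{proposition}[\cite{Skl,CRV,Wen,KMN,CN}]\label{known}
The matrices $T(x)$ commute, and
\begin{gather}
T(\pm1)=1,\qquad T(0)=1+\Delta(0),\qquad T'(-1)=\frac{2M}{1-q},\label{central}\\
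T(x)T(1/x)=1+O\bigl((1+x)^{2N+1}\bigr).\label{sov}
\end{gather}
For $q>0$ they obey the crossing relation $T(x)=\Delta(x)T(1/(qx))$. For $q=0$, $pT$ is a polynomial of degree at most $N+2$.
\end{proposition}

If $p(1)=0$, the identity $T(1)=1$ is read as $(pT)(1)=0$. Relation \eqref{sov} is the homogeneous form of the quadratic SOV system. Indeed, with inhomogeneities $\theta_j$ that system reads $T(-\theta_j)T(-1/\theta_j)=1$. Together with $x=-1$ this gives $2N+1$ zeros of $T(x)T(1/x)-1$, which merge as $\theta_j\to1$.

\subsection{The first excited eigenvalue}

The next lemma is a form of the familiar fact that a monotone chain has an increasing second eigenfunction; compare \cite{Nac}.

\begin{lemma}\label{perron}
The matrix $M$ has an algebraically simple real eigenvalue $E<0$ such that every other nonzero eigenvalue has real part less than $E$.
\end{lemma}

\begin{proof}
Run two configurations that differ at one site with the same clocks. The discrepancy $*$ moves until it is killed at a boundary. Let $\widehat M$ be the generator of this killed chain, whose states are the edges of the cube. If $\nabla f$ denotes the increment of $f$ along an edge, then $\nabla M^{\mathsf T}=\widehat M\nabla$.

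The killed chain is irreducible. It allows the moves $10\to01$, $1{*}\to{*}1$ and ${*}0\to0{*}$, with injection on the left and removal on the right. From any state these lead to ${*}0^{N-1}$, then to $0^{N-1}{*}$, then to $0^{i-1}{*}1^{N-i}$, and finally to any state with $*$ at site $i$.

So $\widehat M$ has a simple dominant eigenvalue $E<0$. The image of $\nabla$ is invariant. It contains the constant vector, which is the gradient of the particle number, and hence it contains the Perron vector. The kernel of $\nabla$ consists of the constants, and the lemma follows.
\end{proof}

From now on $\tau(x)$ is the eigenvalue of $T(x)$ on the corresponding eigenvector. It has real coefficients and depends continuously on $(q,a,b)$.

\section{Baxter equation for the first excited state}

In this section we assume that either $a,b<1$, or $q=0$ and $a=b$.

\subsection{From the SOV relations to a functional equation}

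Write $(x_1,\dots,x_r)_\infty=\prod_i\prod_{n\geq0}(1-q^nx_i)$, and define
\[
D(x)=(ax,bx,-qx,-qx)_\infty,\qquad
F_0(x)=\frac{(1+x)^{2N}}{x^N}(x^2,x^{-2})_\infty,\qquad
F(x)=\frac{F_0(x)}{D(x)D(1/x)} .
\]
Then $D(x)=p(x)D(qx)$, and $F(x)=\Delta(x)F(qx)$ for $q>0$.

\begin{lemma}\label{wronskian}
There is a unique meromorphic function $Q$ with $Q(0)=1$ such that
\begin{equation}\label{baxter}
\tau(x)Q(qx)=Q(x)+\Delta(x)Q(q^2x).
\end{equation}
The function $\Psi=DQ$ is holomorphic for $|x|<1/q$, and there is a real constant $C$ such that
\begin{equation}\label{wr}
\Psi(x)\Psi(1/x)-p(x)p(1/x)\Psi(qx)\Psi(q/x)=C\,F_0(x).
\end{equation}
Both $\Psi$ and $C$ depend continuously on the parameters.
\end{lemma}

\begin{proof}
By \eqref{central}, equation \eqref{baxter} is equivalent to the following recursion for Taylor coefficients:
\[
(1-q^n)\bigl(1-\Delta(0)q^n\bigr)Q_n=\sum_{j<n}\bigl(q^j\tau_{n-j}-q^{2j}\Delta_{n-j}\bigr)Q_j,\qquad n\geq1 .
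\]
Since $\Delta(0)=abq^{N+1}<1$, the $Q_n$ are bounded geometrically, locally uniformly in the parameters. Equation \eqref{baxter} then extends $Q$ meromorphically. In the form
\begin{equation}\label{baxpsi}
\Psi(x)=(p\tau)(x)\Psi(qx)-(p\Delta)(x)\,p(qx)\Psi(q^2x)
\end{equation}
it gives the holomorphy and the continuity of $\Psi$.

Let $W_0$ be the left side of \eqref{wr}. Substitute \eqref{baxpsi} for $\Psi(x)$ and $\Psi(1/x)$. By \eqref{sov} and \eqref{central}, $W_0$ vanishes to order at least $2N+1$ at $-1$ and at least $1$ at $1$. These orders are even, because $W_0(x)=W_0(1/x)$. Hence $W_0/F_0$ is regular at $\pm1$. For $q=0$, both $W_0$ and $F_0$ are Laurent polynomials of degree at most $N+2$, and \eqref{wr} follows.

Let $q>0$. By crossing, \eqref{baxter} at $1/(qx)$ reads
\[
\tau(x)Q(1/x)=\Delta(x)Q(1/(qx))+Q(q/x).
\]
Eliminating $\tau$, we find that $W(x)=Q(x)Q(1/x)-Q(qx)Q(q/x)$ satisfies $W(x)=\Delta(x)W(qx)$. Thus $W/F=W_0/F_0$ is invariant under $x\mapsto qx$. In the annulus $q^{1/2}<|x|\leq q^{-1/2}$ its only remaining possible poles are the simple zeros $x_0=\pm q^{-1/2}$ of $F_0$. There \eqref{baxpsi} gives
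\[
W_0(x_0)=\Psi(qx_0)\bigl[\Psi(x_0)-p(x_0)p(qx_0)\Psi(q^2x_0)\bigr]=0 .
\]
So $W_0/F_0$ is an elliptic function without poles, and is constant. Evaluation at $x=i$ shows that the constant is real and continuous.
\end{proof}

We introduce
\[
G(x)=\frac{Q(x)}{Q(qx)},\qquad Y(x)=\frac{C\,F(x)}{Q(qx)Q(q/x)},
\]
so that \eqref{wr} becomes $G(x)G(1/x)=1+Y(x)$. From \eqref{baxter} and \eqref{central},
\begin{equation}\label{Gvalues}
G(0)=G(-1)=1,\qquad G'(-1)=\frac{2E}{1-q},\qquad \Psi(\pm1)=p(\pm1)\Psi(\pm q).
\end{equation}

\begin{lemma}\label{energy}
Suppose that $C>0$ and that $\Psi$ has no zero in $|x|\leq q$. Put $\omega=\log(1+Y(e^{i\theta}))\geq0$, and let $n_\zeta$ be the order of $G$ at a point $\zeta$ of the open unit disc. Then
\begin{gather}
G(x)=\pm\prod_\zeta\Bigl(\frac{x-\zeta}{1-\zeta x}\Bigr)^{n_\zeta}
\exp\int_{-\pi}^{\pi}\frac{e^{i\theta}+x}{e^{i\theta}-x}\,\frac{\omega\,d\theta}{4\pi},
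\qquad
\int_{-\pi}^{\pi}\frac{\omega\,d\theta}{4\pi}=\sum_\zeta n_\zeta\log\frac1{|\zeta|},\label{pj}\\
\frac{E}{1-q}=\frac14\sum_\zeta n_\zeta\Bigl(\log\frac1{|\zeta|}-2\re\frac{1-\zeta}{1+\zeta}\Bigr)
+\frac1{16\pi}\int_{-\pi}^{\pi}\tan^2(\theta/2)\,\omega\,d\theta .\label{en}
\end{gather}
\end{lemma}

\begin{proof}
On the unit circle $|G|^2=1+Y$. So \eqref{pj} is the Poisson--Jensen formula together with its value at $0$. Take its logarithmic derivative at $x=-1$, which is allowed since $\omega$ vanishes to order $2N+2$ at $\theta=\pm\pi$:
\[
G'(-1)=-\sum_\zeta n_\zeta\frac{1-\zeta}{1+\zeta}+\frac1{8\pi}\int_{-\pi}^{\pi}\bigl(1+\tan^2(\theta/2)\bigr)\omega\,d\theta .
\]
Now use \eqref{Gvalues} and the second identity in \eqref{pj}.
\end{proof}

\subsection{The zeros of the $Q$-function}

The following theorem replaces the usual assumption on the Bethe roots of the first excited state.

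\begin{theorem}\label{zeros}
We have $C>0$. The function $\Psi$ has exactly two zeros $z,\bar z$ in the open unit disc, and
\begin{equation}\label{quant}
\sqrt q<|z|<1,\qquad \im z<0,\qquad \log Y(z)=i\pi .
\end{equation}
Here $\log Y$ is the branch on $\{\sqrt q<|x|\leq1,\ \im x<0\}$ that is real on the unit circle.
\end{theorem}

\begin{proof}
The set of admitted parameters is connected. We show that the statement holds at one point, and that the set where it holds is open and closed.

We first record three facts. At a nonreal zero of $\Psi$ in the half-annulus, \eqref{wr} gives $Y=-1$, provided $\Psi$ has no zero in $|x|\leq\sqrt q$. Next, suppose that $C>0$ and that $\Psi$ has no zero in $|x|\leq q$. By \eqref{wr} and \eqref{Gvalues}, $\Psi$ then has no zero on the unit circle, with one exception: if $q=0$ and $a=b=1$, it has a zero at $1$, which is simple by \eqref{wr}. Finally, when the branch in the statement is defined, the boundary values of $\im\log Y$ on the real axis are fixed by the zeros and poles of $F$. The value is $(N+1)\pi$ on the negative segment. On the positive segment it is $\pi$ to the left of $\min(a,b,1/a)$, and $0$ or $-\pi$ to the right.

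\emph{Starting point.} Let $q=0$ and $a=b\to\infty$. In the limit the chain has $N+1$ absorbing configurations $0\cdots01\cdots1$. To first order in $1/a$ it performs a symmetric random walk on them. Hence
\[
aE\to-2(1-\cos\theta_0),\qquad \theta_0=\frac{\pi}{N+1}.
\]
For $x\neq0$ the limit of $T(x)$ acts as the identity on these configurations, so $\Psi/a^2\to x^2$. We may therefore write
\[
\Psi(x)=(1-x/z_1)(1-x/z_2)\prod_{j=1}^N(1-\zeta_jx),\qquad z_i,\zeta_j\to0 .
\]
The value $\Psi(-1)=(1+a)^2$ gives $a^2z_1z_2\to1$. By \eqref{wr}, the $z_i$ and the nonzero $\zeta_j$ solve
\[
(ax)^N(1-ax)^2(1-x/a)^2=Ca^{N-2}(1+x)^{2N}(1-x^2)^2 .
\]
One of the $z_i$ is $O(1/a)$, so $Ca^{N-2}$ is bounded and all these roots are $O(1/a)$. The values of $\Psi(1)/\Psi(-1)$ and $G'(-1)$ now give
\[
\sum z_i+\sum\zeta_j=\frac2a+O(a^{-2}),\qquad
\sum z_i-\sum\zeta_j=\frac2a+2E+O(a^{-2}).
\]
It follows that $az_{1,2}\to e^{\mp i\theta_0}$. For $z=z_1$,
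\[
\im\log F(z)\to\pi+N\theta_0-2\arg(1-e^{-i\theta_0})=\pi .
\]
Since $CF(z)=-1$ with $C$ real, this imaginary part belongs to $\pi\mathbb Z$. So it equals $\pi$ for large $a$, and then $C>0$.

\emph{Openness.} The number of zeros in the disc can change only through the exceptional zero at $1$. For $a=b$ near $1$ that zero stays real and simple. It cannot enter $(0,1)$, since it would be the only zero there, while $\Psi(0)=1$ and $\Psi(1)=(1-a)^2>0$. The value $\log Y(z)$ lies in $i\pi+2i\pi\mathbb Z$, so it is locally constant.

\emph{Closedness.} At a limit point we have $C\geq0$, $z\neq0$ and $\sqrt q\leq|z|\leq1$. The function $\Psi$ vanishes at $z$ and $\bar z$, doubly if $z$ is real, and has no other zero in the open disc.

Suppose that $C=0$. Then $|G|=1$ on the circle, and $G$ is holomorphic in the disc. The latter is clear for $a,b\leq1$. For $a=b>1$, equation \eqref{wr} forces $z=\bar z=1/a$, which cancels the double pole. Since $G(0)=1$, the maximum principle gives $G=1$ and $E=0$, contrary to Lemma \ref{perron}. Hence $C>0$, and consequently $|z|<1$.

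Suppose that $|z|=\sqrt q$. Then $q/z=\bar z$, so the left side of \eqref{wr} vanishes at $z$, doubly if $z$ is real. But on this circle $F_0$ has only the simple zeros $\pm\sqrt q$. Hence $|z|>\sqrt q$.

Suppose that $z$ is real. Since $1/Y(z)=-1$, it is not a pole of $Y$. The boundary values of $\im\log Y$ force $0<z<\min(a,b,1/a)$. The function $\log(1/\zeta)-2(1-\zeta)/(1+\zeta)$ is positive and decreasing on $(0,1)$. In the disc, $G$ has a double zero at $z$ and at most a double pole at $1/a>z$. So \eqref{en} gives $E>0$, a contradiction. Thus $z$ is interior to the half-annulus, and \eqref{quant} passes to the limit.
\end{proof}

\section{Convergence of the spectrum}

We now adopt the scaling \eqref{scaling} and set $g_N=-8\ep^{-4}E$. Let $\mu_N$, $P^N_t$ and $\mathcal E_N$ be the stationary law, the semigroup and the Dirichlet form of the accelerated chain. Put $\delta=\ell/N=\ep^2/4$. The profile $X^N$ is the linear interpolation of $X^N(j\delta)=\frac\ep2\sum_{i\leq j}(2\eta_i-1)$. In this section, constants $K$ may depend on $\ell,u,v$.

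\subsection{The stationary process}

Let $\beta_N$ be the uniform measure on $\{0,1\}^N$, and put $V=\log(\mu_N/\beta_N)$ and $S_j=\eta_1+\dots+\eta_j$.

\begin{lemma}\label{lipschitz}
We have $|V(\eta)-V(\eta')|\leq K\ep\max_j|S_j-S'_j|$. Moreover $\sup_N\beta_N[e^{r|V|}]<\infty$ for every $r>0$.
\end{lemma}

\begin{proof}
For our rates and $ab<1$, the matrix ansatz of Enaud and Derrida \cite{ED}, in the form given in \cite{BLD1}, states that
\[
\mu_N(\eta)\ \propto\ \sum a^{n_0}b^{n_N}\prod_{j=0}^N(1-q^{n_j}).
\]
The sum is over positive integers with $n_j-n_{j-1}\in\{\eta_j-1,\eta_j\}$. Let $d=\max_j|S_j-S_j'|$. The map $n_j\mapsto n_j+S'_j-S_j+d$ sends the sequences for $\eta$ injectively to sequences for $\eta'$. It decreases no $n_j$, so $\mu_N(\eta')\geq a^db^{2d}\mu_N(\eta)$. This proves the first claim. The second follows from the bounded differences inequality, because $N\ep^2=4\ell$ and $\beta_N[e^V]=1$.
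\end{proof}

In particular $X^N$ is tight under $\mu_N$, and all exponential moments of $\|X^N\|_\infty$ are bounded. We pass to a subsequence along which its law converges, and call the limit $\mu$. For $\ell=1$ the next lemma is contained in \cite{CS,Par1,CK}. Stationarity allows a short proof for every $\ell$.

\begin{lemma}\label{process}
The law $\mu$ is stationary for the open KPZ equation. For the stationary processes, $(X^N_0,X^N_t)$ converges in law to $(X_0,X_t)$.
\end{lemma}

\begin{proof}
Let $H_0$ be $-2$ times the net number of particles that have entered on the left, and let $H_j-H_{j-1}=2\eta_j-1$. We use G\"artner's transform
\[
Z_j=\exp\bigl(\ep H_j/2+8\ep^{-4}(1-\sqrt q)^2t\bigr).
\]
A jump across bond $j$ multiplies $Z_j$ by $q^{\pm1}$. The drifts of $Z_j$, $0<j<N$, and of $Z_0$ are
\[
\frac{\sqrt q}{2\delta^2}(Z_{j+1}-2Z_j+Z_{j-1}),\qquad
\frac{\sqrt q}{2\delta^2}\bigl(Z_1-Z_0-\delta(u-\tfrac12+o(1))Z_0\bigr),
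\]
and symmetrically for $Z_N$ with $v$. Let $\varphi$ be smooth and satisfy the boundary conditions in \eqref{she}. Up to errors $o(1)\|Z\|_\infty$ and $o(1)\|Z\|^2_\infty$, the process $\langle Z,\varphi\rangle=\delta\sum_jZ_j\varphi(j\delta)$ has drift $\frac12\langle Z,\varphi''\rangle$ and bracket density
\[
\delta\sum_jZ_j^2\varphi(j\delta)^2\cdot2\,\mathbf 1\{\eta_j\neq\eta_{j+1}\}.
\]
Under $\beta_N$ the last factor averages to $1$ on every macroscopic interval, and the profile is tight. By Lemma \ref{lipschitz} and stationarity, the same is true for the process at each time.

Choose a positive test function $\varphi_0$. The processes $\log\langle Z,\varphi_0\rangle$ and $\langle Z,\varphi\rangle/\langle Z,\varphi_0\rangle$ have jumps $O(\ep)$. Their drifts and bracket densities are stationary and bounded in $L^2$. They are therefore tight, with continuous limits. Together with tightness of the profiles, this gives subsequential convergence of $Z$ with values in $C[0,\ell]$, both at fixed times and in measure in time. For any limit,
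\[
\langle Z_t,\varphi\rangle-\langle Z_0,\varphi\rangle-\frac12\int_0^t\langle Z_s,\varphi''\rangle\,ds
\]
is a continuous local martingale with bracket $\int_0^t\langle Z_s^2,\varphi^2\rangle ds$. By martingale representation and pathwise uniqueness for the linear equation \eqref{she}, the limit is its solution with $Z_0=e^{X_0}$. Stationarity passes to the limit.
\end{proof}

\subsection{Compactness}

Convergence in law does not imply convergence of gaps. We need compactness in the sense of \cite{KS}, which we obtain by the perturbation method of \cite{AS}. Realize $X^N\sim\mu_N$ and $X\sim\mu$ on one probability space, with $X^N\to X$ almost surely. Then $L^2(\mu_N)$ and $L^2(\mu)$ are subspaces of a single Hilbert space $\mathcal H$.

\begin{lemma}\label{compact}
Let $f_N\in L^2(\mu_N)$ be real, with $\|f_N\|^2+\mathcal E_N(f_N)$ bounded. Then a subsequence converges in $\mathcal H$ to an element of $L^2(\mu)$. If $\mathcal E_N(f_N)\to0$, the limit is constant.
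\end{lemma}

\begin{proof}
Let $\eta^i$ be $\eta$ with site $i$ flipped, and $\eta^{ij}$ be $\eta$ with sites $i,j$ exchanged. Divide the chain into $k$ intervals $B$ of nearly equal length, and set
\[
\mathcal Df=\sum_i\bigl(f(\eta^i)-f(\eta)\bigr)^2,\qquad
\mathcal D_kf=\sum_B\frac1{|B|}\sum_{i,j\in B}\bigl(f(\eta^{ij})-f(\eta)\bigr)^2 .
\]
An exchange is achieved by carrying the content of $i$ to $j$ by adjacent transpositions, and then carrying the content of $j$ back. A flip is achieved by carrying the content of $i$ to site $1$, flipping it, and carrying it back. Each step is a bijection of the cube, and along these paths the $S_j$ stay within $2$ of their initial values. So $\mu_N$ changes by a bounded factor. All elementary moves have rate at least $N^2/K$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{paths}
\mu_N[\mathcal Df]\leq K\mathcal E_N(f),\qquad
\mu_N[\mathcal D_kf]\leq Kk^{-2}\mathcal E_N(f).
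\end{equation}

By \eqref{paths} and Lemma \ref{lipschitz}, $\beta_N[\mathcal D(f_Ne^{V/2})]$ is bounded. The logarithmic Sobolev inequality on the cube \cite{Gro} shows that $f_N^2e^V$ is uniformly integrable under $\beta_N$. Also $\beta_N(|f_N|>R)\leq K\mu_N(|f_N|>R)^{1/2}\leq K/R$. Hence truncating $f_N$ at a large level $R$ changes it uniformly little in $L^2(\mu_N)$. Truncation does not increase $\mathcal E_N$, so we may assume $|f_N|\leq R$. For uniformly bounded functions, closeness in $L^2(\beta_N)$ implies closeness in $L^2(\mu_N)$.

Let $\chi$ be a Lipschitz cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For large $R'$, the function $\hat f_N=\chi(V/R')f_N$ is close to $f_N$, and
\[
\beta_N[\mathcal D\hat f_N]\leq Ke^{2R'}\mathcal E_N(f_N)+K\frac{R^2}{R'^2},\qquad
\beta_N[\mathcal D_k\hat f_N]\leq K\frac{e^{2R'}}{k^2}\mathcal E_N(f_N)+K\frac{R^2}{R'^2}.
\]
Choose $R'$ large and then $k$ large. The Bernoulli--Laplace form $\mathcal D_k$ has a spectral gap bounded below uniformly in the block sizes and particle numbers \cite{DS}. So $\hat f_N$ is close to its average $\bar f_N$ over permutations within blocks.

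Since $\beta_N[\mathcal D\bar f_N]$ is bounded, $\bar f_N$ is close to the truncation of its Walsh expansion at a large fixed degree. This truncation is a polynomial in the $k$ normalized block sums. Its coefficients are bounded, because normalized Krawtchouk polynomials converge to Hermite polynomials. Clip it at $\pm R$. The block sums converge almost surely to increments of $X$, so we obtain a relatively compact sequence in $\mathcal H$ with limit points in $L^2(\mu)$. It approximates $f_N$ as well as we please, which proves the first claim.

If $\mathcal E_N(f_N)\to0$, the bound on $\mathcal D\hat f_N$ and the Poincar\'e inequality on the cube show that $\hat f_N$ is close to a constant.
\end{proof}

\begin{theorem}\label{convergence}
The operator $P_t$ is compact for $t>0$, and $g_N\to g\in(0,\infty]$. If $g<\infty$, there is a nonzero real $f\in L^2(\mu)$ with $P_tf=e^{-gt}f$ for all $t$.
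\end{theorem}

\begin{proof}
For a bounded sequence $f_N\in L^2(\mu_N)$, write $f_N\rightharpoonup f\in L^2(\mu)$ if $\mu_N[f_N\varphi]\to\mu[f\varphi]$ for all bounded continuous $\varphi$. If in addition $\limsup\|f_N\|\leq\|f\|$, then $f_N\to f$ in $\mathcal H$.

Suppose that $f_N$ is bounded and that $P^N_rf_N\rightharpoonup P_rf$ for all $r>0$. We claim that $P^N_tf_N\to P_tf$ in $\mathcal H$ for $t>0$. Pass to a subsequence along which $\|P^N_tf_N\|$ converges. We have $\int_0^t\mathcal E_N(P^N_rf_N)\,dr\leq\|f_N\|^2/2$. By Fatou's lemma, for almost every $r<t$ the integrand is bounded along a further subsequence. Along it, Lemma \ref{compact} gives $P^N_rf_N\to P_rf$. Hence $\lim\|P^N_tf_N\|\leq\|P_rf\|$, and the claim follows as $r\uparrow t$. The same argument applies to the adjoint semigroups, which have the same Dirichlet forms.

By Lemma \ref{process}, the hypothesis of the claim holds for the adjoints when $f_N=\varphi(X^N)$. So $P^{N*}_r\varphi\to P^*_r\varphi$ in $\mathcal H$. By duality, the hypothesis then holds for $P^N_r$ whenever $f_N\rightharpoonup f$.

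Extend $P_t^N$ and $P_t$ by zero on the orthogonal complements of their domains in $\mathcal H$. We have shown that $P^N_tf_N\to P_tf$ strongly whenever $f_N\to f$ weakly in $\mathcal H$, and likewise along subsequences. This implies that $P_t$ is compact and that $\|P^N_t-P_t\|\to0$.

The spectral radius is continuous at a compact operator. For $P_t^N-\Pi$ it equals $e^{-tg_N}$ by Lemma \ref{perron}, and for $P_t-\Pi$ it equals $e^{-tg}$. Thus $g_N\to g$.

Finally, let $f_N$ be the normalized real eigenfunction for $-g_N$. It has mean zero and $\mathcal E_N(f_N)=g_N$. By Lemma \ref{compact}, $g\neq0$. If $g<\infty$, a strong limit point of $f_N$ is the required eigenfunction.
\end{proof}

\section{Baxter equation for the open KPZ equation}

\begin{theorem}\label{exact}
Let $\ell>0$ and $u,v\geq0$. Then $0<g<\infty$. There exist $C>0$, a point $\la_0=\xi+i\kappa$ with $0<\xi<\frac12$ and $\kappa>0$, and an even function $\omega\geq0$ with the following properties. Define
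\begin{gather*}
G(\la)=\frac{(\la-\la_0)(\la-\bar\la_0)}{(\la+\la_0)(\la+\bar\la_0)}
\exp\int_{\mathbb R}\frac{\omega(k)}{\la-ik}\frac{dk}{2\pi},\qquad
Q(\la)=\prod_{n\geq0}G(\la+n)\qquad(\re\la>0),\\
Y(\la)=C\,e^{\ell\la^2}\frac{\Gamma(u\pm\la)\Gamma(v\pm\la)}{\Gamma(\pm2\la)\,Q(1+\la)Q(1-\la)} .
\end{gather*}
Let $\log Y$ be the branch on $\{0\leq\re\la<\frac12,\ \im\la>0\}$ that is real on the imaginary axis. Then
\begin{equation}\label{system}
\omega(k)=\log\bigl(1+Y(ik)\bigr),\qquad
\int_{\mathbb R}\omega(k)\,dk=8\pi\xi,\qquad
\log Y(\la_0)=i\pi,
\end{equation}
and
\begin{equation}\label{gformula}
g=-\frac13\re\la_0^3-\frac1{8\pi}\int_{\mathbb R}k^2\omega(k)\,dk .
\end{equation}
\end{theorem}

The first equation in \eqref{system} is \eqref{intro} on the imaginary axis. The second gives $\log G(\la)\sim4g\la^{-3}$ at $+\infty$, so the product defining $Q$ converges.

\begin{proof}
Put $x=e^{-\ep\la}$ and regard the functions of Section 3 as functions $G_N,Q_N,Y_N$ of $\la$. The zero $z$ becomes $\la_N=\xi_N+i\kappa_N$. By Theorem \ref{zeros}, $0<\xi_N<\frac12$ and $0<\kappa_N<\pi/\ep$. Let $\omega_N(k)=\log(1+Y_N(ik))$ for $|k|\leq\pi/\ep$. By \eqref{pj},
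\begin{equation}\label{mass}
\int\omega_N\,dk=8\pi\xi_N<4\pi .
\end{equation}
Below, $K$ depends only on $u,v$, while $K_\ell$ may also depend on $\ell$.

\emph{Logarithmic derivatives.} For $\re\la>\xi_N$, formula \eqref{pj} reads
\[
\log G_N(\la)=\int\frac\ep2\coth\frac{\ep(\la-\sigma)}2\,d\rho(\sigma).
\]
Here $\rho$ is $\omega_N\,dk/2\pi$ on the imaginary axis, minus length measure on the two horizontal segments $[-\xi_N,\xi_N]\pm i\kappa_N$. Its total variation is $8\xi_N<4$. The derivative of the kernel is bounded by $(\re(\la-\sigma))^{-2}$. Hence
\begin{equation}\label{logder}
|G_N'/G_N|(\la)\leq4(\re\la-\tfrac12)^{-2}\qquad(\re\la>\tfrac12),
\end{equation}
and $Q_N'/Q_N$ is bounded for $\re\la\geq\frac34$. The exponential factor of $G_N$ alone has bounded logarithmic derivative for $\re\la\geq\frac12$.

Next, $F$ is a constant times $\cosh^{2N}(\ep\la/2)\,r_N(\la)\,U(x)U(1/x)$, where
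\[
r_N=\frac{\ep^2(1-x^2)(1-x^{-2})}{(1-ax)(1-a/x)(1-bx)(1-b/x)},\qquad
U(x)=\frac{(q^{1/2}x,\,qx,\,-q^{1/2}x)_\infty}{(qax,\,qbx,\,-qx)_\infty}.
\]
The second derivative of $\log(1\pm e^{-\ep\la})$ is bounded by $(\re\la)^{-2}$. So the logarithmic derivative of $(\pm q^\alpha x)_\infty/(\pm q^\beta x)_\infty$ is at most
\[
|\alpha-\beta|\sum_{n\geq0}\bigl(\re\la+\min(\alpha,\beta)+n\bigr)^{-2}.
\]
Altogether, on the strip $|\re\la|\leq\frac14$,
\begin{equation}\label{shape}
Y_N=c_N\cosh^{2N}(\ep\la/2)\,r_N\,e^{\psi_N},\qquad c_N>0,\quad\psi_N(0)=0,\quad|\psi_N'|\leq K .
\end{equation}
For $|\im\la|\leq\pi/\ep$ in this strip we have $|\cosh(\ep\la/2)|^{2N}\leq K_\ell\, e^{-4\ell(\im\la)^2/\pi^2}$. Also $r_N(ik)\leq Kk^{-2}$, and $|r_N|\leq K$ when $|\im\la|\geq1$.

\emph{Bounds on $c_N$ and $\la_N$.} On $1\leq k\leq2$ we have $Y_N(ik)\geq c_N/K_\ell$. So \eqref{mass} gives $c_N\leq K_\ell$.

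Now follow $\arg Y_N$ along the horizontal segment from $i\kappa_N$ to $\la_N$. By \eqref{quant} it increases by $\pi$. Separate from $Y_N$ the power of $\cosh$, the factors $r_N$ and $1-q/x^2$, and the rational part of $G_N(1-\la)$. The last three consist of a fixed number of factors linear in $x$ or $1/x$, and each of these changes its argument by at most $\pi$. What remains has logarithmic derivative bounded by $K$. Therefore
\[
2N\arctan\bigl(\tanh(\ep\xi_N/2)\tan(\ep\kappa_N/2)\bigr)\leq K,
\]
and for large $N$ this gives
\begin{equation}\label{phase}
\ell\,\xi_N\kappa_N\leq K .
\end{equation}
If $\xi_N\geq\frac14$, this bounds $\kappa_N$. If $\xi_N<\frac14$, then $\kappa_N$ is bounded because $|Y_N(\la_N)|=1$ and \eqref{shape} has Gaussian decay.

\emph{The limit.} Along a subsequence, $c_N\to c\geq0$, $\la_N\to\la_0$, and $\psi_N\to\psi$ locally uniformly. Then $\omega_N\to\omega$ away from $0$. The bounds above justify dominated convergence in \eqref{mass}, \eqref{pj} and \eqref{en}. In \eqref{en}, the pole of $\tan^2$ is absorbed by one factor $\cos^2$. We obtain the second equation of \eqref{system}, the convergence $G_N\to G$, and formula \eqref{gformula}. In particular $g<\infty$.

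By Theorem \ref{convergence}, $g>0$. So \eqref{gformula} gives $\re\la_0^3<0$, that is,
\begin{equation}\label{sector}
0<\xi<\sqrt3\,\kappa .
\end{equation}
Hence $\omega\neq0$ and $c>0$. By \eqref{logder}, $Q_N(\la)/Q_N(1)\to Q(\la)/Q(1)$ for $\re\la>0$. The convergence of the $q$-Gamma function to the Gamma function then shows that $1/Y_N\to1/Y$ on $\{|\re\la|<1,\ \im\la>0\}$, for some $C>0$. In particular $1/Y(\la_0)=-1$. This excludes $\xi=\frac12$, for which $Q(1-\la_0)=Q(\bar\la_0)=0$. The other two equations of \eqref{system} now pass to the limit.
\end{proof}

\section{Long intervals and the dynamical exponent}

\subsection{The limiting constants}

Let $\nu\in\{0,1,2\}$ be the number of the parameters $u,v$ that vanish. Consider, for real $m$ and $s$ in the open first quadrant, the equation
\begin{equation}\label{curve}
s^2+2(1-\nu)\log s+m=(2-\nu)i\pi .
\end{equation}
Its solutions $s=\varrho e^{i\phi}$ form the curve
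\[
\varrho^2\sin2\phi=(2-\nu)\pi-2(1-\nu)\phi,\qquad 0<\phi<\pi/2 .
\]
On this curve put $\omega_m(k)=\log(1+e^{m-k^2}k^{2-2\nu})$ and
\begin{equation}\label{gamma}
J=-\frac13\re s^3-(1-\nu)\re s-\frac1{8\pi}\int_{\mathbb R}(k^2-1+\nu)\,\omega_m(k)\,dk,
\qquad \gamma_\nu=\sup J .
\end{equation}

\begin{lemma}\label{constant}
The function $I=\frac1{8\pi}\int\omega_m\,dk-\re s$ has at most one zero on the curve. At such a zero,
\[
\gamma_\nu=-\frac13\re s^3-\frac1{8\pi}\int_{\mathbb R}k^2\omega_m\,dk .
\]
Moreover $\gamma_\nu>0$.
\end{lemma}

\begin{proof}
On the curve $|s|>1$, so $dm/ds=-2(s+(1-\nu)/s)$ has negative real part. Thus $m$ is a coordinate on the curve, $\re s$ decreases with $m$, and $I$ is strictly increasing. Denote $d/dm$ by a prime. Equation \eqref{curve} and an integration by parts in $k$ give
\[
s^2s'+(1-\nu)s'=-\frac s2,\qquad
\int(k^2-1+\nu)\,\omega_m'\,dk=\frac12\int\omega_m\,dk .
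\]
Hence $J'=-I/2$, and a zero of $I$ is the maximum point of $J$. Substituting $I=0$ in \eqref{gamma} gives the stated formula.

For positivity, take $\phi=\pi/3$. Then $\varrho^2=2\pi(4-\nu)/(3\sqrt3)$ and $e^m=\varrho^{2\nu-2}e^{\varrho^2/2}$. The first two terms of $J$ add up to $\varrho^3/3-(1-\nu)\varrho/2$, which exceeds $2$ in all three cases. For the integral, use $\omega_m\leq e^{m-k^2}k^{2-2\nu}$, and for $\nu=2$ also $\int\omega_m\leq\int\log(1+e^mk^{-2})\,dk=2\pi e^{m/2}$. The subtracted term is then at most $0.13$, $0.22$ and $1.29$ for $\nu=0,1,2$ respectively. So $J>0$ at this point.
\end{proof}

\subsection{Asymptotics of the gap}

\begin{theorem}\label{main}
Fix $u,v\geq0$, and let $\nu$ be the number of them that vanish. The relaxation rate \eqref{gap} of the open KPZ equation satisfies
\[
\lim_{\ell\to\infty}\ell^{3/2}\,g(\ell,u,v)=\gamma_\nu\in(0,\infty).
\]
\end{theorem}

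\begin{proof}
Take the solution constructed in Theorem \ref{exact} and put $s_\ell=\sqrt\ell\,\la_0$. By \eqref{phase} and \eqref{sector},
\[
0<\re s_\ell\leq K,\qquad \arg s_\ell>\pi/6,
\]
with $K$ independent of $\ell$. The limit of $r_N$ is $-4\la^2/((u^2-\la^2)(v^2-\la^2))$. So on a strip $|\re\la|\leq\delta_0$, with $\delta_0>0$ depending only on $u,v$, formula \eqref{shape} gives
\begin{equation}\label{scaled}
\log Y(s/\sqrt\ell)=m_\ell+s^2+(1-\nu)\log(-s^2)+O\bigl(|s|/\sqrt\ell\bigr),\qquad\im s>0 .
\end{equation}
Here $m_\ell$ is real and the error is uniform. For large $\ell$ the strip contains $\la_0$.

The second equation of \eqref{system} becomes
\begin{equation}\label{scaledmass}
\int_{\mathbb R}\log\bigl(1+Y(ik/\sqrt\ell)\bigr)\,dk=8\pi\re s_\ell\leq K,
\end{equation}
so $m_\ell$ is bounded above. Since $|Y(\la_0)|=1$, the real part of \eqref{scaled} then shows that $s_\ell$ is bounded.

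Suppose that $m_\ell\to-\infty$ along a sequence. The same real part forces $\nu=2$ and $s_\ell\to0$. The imaginary part of $\log Y(\la_0)=i\pi$ then gives $\arg s_\ell\to0$, a contradiction. Hence $(m_\ell,s_\ell)$ is bounded.

Let $(m,s)$ be a limit point. By dominated convergence in \eqref{scaledmass}, $8\pi\re s=\int\omega_m>0$. Since also $\arg s\geq\pi/6$, the point $s$ lies in the open first quadrant. The condition $\log Y(\la_0)=i\pi$ becomes \eqref{curve}. So $(m,s)$ is the unique zero of $I$, and the whole family converges to it. Multiply \eqref{gformula} by $\ell^{3/2}$ and use dominated convergence once more. The limit is $\gamma_\nu$ by Lemma \ref{constant}.
\end{proof}

\subsection{Comparison with Bethe ansatz predictions}

For $\nu=0$, equation \eqref{curve} says that $s^2=W_1(e^{-m})$, where $W_1$ is a branch of the Lambert function. The branches $W_{\pm1}$ are the ones selected by Godreau and Prolhac \cite{GP1} for the gap of the open TASEP, for which they obtain $3.578\ldots\times N^{-3/2}$. A numerical evaluation of \eqref{gamma}, which the proofs do not use, gives $\gamma_0\approx3.58$. KPZ universality predicts this agreement, since in our normalization the two models have the same nonlinearity and the same stationary roughness.

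\section*{Conclusion and outlook}

For $u,v\geq0$ the open KPZ semigroup is compact, and its spectral gap is attained by a real eigenvalue. The corresponding relaxation time is asymptotic to $\ell^{3/2}/\gamma_\nu$. The SOV relations enter through the functional equation \eqref{wr}. Its sign structure confines two zeros of $Q$ to the annulus $\sqrt q<|x|<1$ for every asymmetry, and this is what makes the continuum limit controllable.

Three questions remain open here. We have proved that the gap satisfies \eqref{system} and \eqref{gformula} at each length, but not that this system has only one solution. The phases with $u<0$ or $v<0$ are not covered, because poles of $Q$ then enter the right half-plane. Finally, our result concerns the exponential rate in $L^2(\mu)$. A bound on the mixing time from the worst initial profile would require control of the prefactor as well.

\begin{thebibliography}{99}

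\bibitem{AS} S. Aida, I. Shigekawa. Logarithmic Sobolev inequalities and spectral gaps: perturbation theory. \emph{J. Funct. Anal.} 126 (1994).

\bibitem{BLD1} G. Barraquand, P. Le Doussal. Stationary measures of the KPZ equation on an interval from Enaud--Derrida's matrix product ansatz representation. \emph{J. Phys. A} 56 (2023).

\bibitem{BLD2} G. Barraquand, P. Le Doussal. Large time cumulants of the KPZ equation on an interval. Preprint (2025).

\bibitem{CDZ} A. Contreras Hip, S. Das, A. Zitridis. Fluctuation exponents of the open KPZ equation in the maximal current phase. Preprint (2025).

\bibitem{CK} I. Corwin, A. Knizel. Stationary measure for the open KPZ equation. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{CS} I. Corwin, H. Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{CN} N. Cramp\'e, R. I. Nepomechie. Equivalent T-Q relations and exact results for the open TASEP. arXiv:1806.07748.

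\bibitem{CRV} N. Cramp\'e, E. Ragoucy, M. Vanicat. Integrable approach to simple exclusion processes with boundaries. Review and progress. arXiv:1408.5357.

\bibitem{DS} P. Diaconis, M. Shahshahani. Time to reach stationarity in the Bernoulli--Laplace diffusion model. \emph{SIAM J. Math. Anal.} 18 (1987).

\bibitem{DGK} A. Dunlap, Y. Gu, T. Komorowski. Fluctuation exponents of the KPZ equation on a large torus. \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{ED} C. Enaud, B. Derrida. Large deviation functional of the weakly asymmetric exclusion process. \emph{J. Stat. Phys.} 114 (2004).

\bibitem{FS} P. L. Ferrari, D. Schmid. Mixing times for the open ASEP at the triple point. arXiv:2501.03951.

\bibitem{dGE1} J. de Gier, F. H. L. Essler. Exact spectral gaps of the asymmetric exclusion process with open boundaries. \emph{J. Stat. Mech.} (2006) P12011.

\bibitem{dGE2} J. de Gier, F. H. L. Essler. Slowest relaxation mode of the partially asymmetric exclusion process with open boundaries. arXiv:0806.3493.

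\bibitem{GP1} U. Godreau, S. Prolhac. Spectral gaps of open TASEP in the maximal current phase. arXiv:2005.04461.

\bibitem{GP2} U. Godreau, S. Prolhac. Riemann surface crossover for the spectral gaps of open TASEP. arXiv:2104.03143.

\bibitem{Gro} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975).

\bibitem{GuP} M. Gubinelli, N. Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986) 889.

\bibitem{KMN} N. Kitanine, J.-M. Maillet, G. Niccoli. Open spin chains with generic integrable boundaries: Baxter equation and Bethe ansatz completeness from separation of variables. \emph{J. Stat. Mech.} (2014) P05015.

\bibitem{KM} A. Knizel, K. Matetski. The strong Feller property of the open KPZ equation. Preprint (2022).

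\bibitem{KS} K. Kuwae, T. Shioya. Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11 (2003).

\bibitem{LP} A. Lazarescu, V. Pasquier. Bethe Ansatz and Q-operator for the open ASEP. arXiv:1403.6963.

\bibitem{Nac} \c{S}. Nacu. Glauber dynamics on the cycle is monotone. \emph{Probab. Theory Related Fields} 127 (2003).

\bibitem{Par1} S. Parekh. The KPZ limit of ASEP with boundary. \emph{Comm. Math. Phys.} 365 (2019).

\bibitem{Par2} S. Parekh. Ergodicity results for the open KPZ equation. Preprint (2022).

\bibitem{Pro} S. Prolhac. Perturbative solution for the spectral gap of the weakly asymmetric exclusion process. \emph{J. Phys. A} 50 (2017).

\bibitem{Sch} D. Schmid. Mixing times for the TASEP in the maximal current phase. arXiv:2104.12745.

\bibitem{SS} D. Schmid, A. Sly. Mixing times for the TASEP on the circle. Preprint (2022).

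\bibitem{Skl} E. K. Sklyanin. Boundary conditions for integrable quantum systems. \emph{J. Phys. A} 21 (1988) 2375.

\bibitem{Wen} F.-K. Wen, Z.-Y. Yang, S. Cui, J.-P. Cao, W.-L. Yang. Spectrum of the open asymmetric simple exclusion process with arbitrary boundary parameters. \emph{Chin. Phys. Lett.} 32 (2015).

\end{thebibliography}
\end{document}
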